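\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand\themthm{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\bR{\mathbb{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fu{\mathfrak{u}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fso{\mathfrak{so}}
\newcommand\fz{\mathsf{f}_0}
\newcommand\fy{\mathsf{f}_\infty}
\newcommand\inv{^{-1}}
\newcommand\pa{\partial}
\newcommand\Sg{\Sigma_g}
\newcommand\SP{\Sigma_{\mathcal{P}}}
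\newcommand\Up{U_{>0}}

\title{A topological proof of Wolpert's formula\\ for all spaces of $\Theta$-positive representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group with a $\Theta$-positive structure. We describe the positive representations of a closed surface group in $G$ by cocycles on a decomposition of the surface into hexagons and squares, and we compute the Goldman symplectic form in the resulting Fenchel-Nielsen coordinates. For split $G$ of any type this gives global Darboux coordinates on the Hitchin component. For every other positive structure global Darboux coordinates do not exist, and the space of positive representations is symplectomorphic to the product of a symplectic vector space and a character variety of an orbifold.
\end{abstract}

\begin{center}{\bf Introduction}\end{center}

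Let $\Sg$ be a closed oriented surface of genus $g\ge2$, and $\cP=\{\delta_i\}_{i=1}^{3g-3}$ a pants decomposition by oriented curves, with pairs of pants $P_1,\dots,P_{2g-2}$. Wolpert \cite{W} proved that the lengths and twists of the curves are Darboux coordinates on the Teichm\"uller space:
\begin{equation}\label{eq:W}
\omega_{\rm WP}=\sum_i d\tau_i\wedge dl_i .
\end{equation}
Kawazumi \cite{Ka} derived \eqref{eq:W} from a normalized cocycle on a decomposition of $\Sg$ into hexagons and squares, and observed that in higher rank the hexagons need a new idea. In this paper we compute the contribution of a hexagon for every group with a positive structure.

Throughout, $G$ is a connected simple adjoint real Lie group with a $\Theta$-positive structure in the sense of Guichard and Wienhard \cite{GW}, and $B$ is a positive multiple of its Killing form. We write $\cT$ for the space of conjugacy classes of positive representations of $\Gamma=\pi_1(\Sg)$ in $G$, and $\omega$ for the Goldman form defined by $B$. The space $\cT$ is a union of components of the character variety \cite{GLW,BGLPW}. The positive structure determines a split subalgebra $\fg_\Theta\subset\fg$ with Cartan subalgebra $\fa$ of dimension $r=|\Theta|$, a semisimple group $M$ with Cartan involution $\sigma$, and an integer $m$ (see \S1). The possibilities are as follows.
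\begin{center}\small
\begin{tabular}{l|l|l|c}
$\fg$ & $\fg_\Theta$ & $\fm=\mathrm{Lie}(M)$ & $m$\\ \hline
split, $\Theta=\Delta$ & $\fg$ & $0$ & $0$\\
tube type, rank $\ge2$ & $\fsl_2(\bR)$ & $\fsl_n(\bR),\ \fsl_n(\mathbb C),\ \fsl_n(\mathbb H),\ \fso(1,n),\ \mathfrak e_{6(-26)}$ & $1$\\
$\fso(p,q)$, $3\le p<q$ & $\fso(p-1,p)$ & $\fso(1,q-p+1)$ & $p-1$\\
restricted roots $F_4$ & split $G_2$ & $\fsl_3(\bR),\ \fsl_3(\mathbb C),\ \fsl_3(\mathbb H),\ \mathfrak e_{6(-26)}$ & $3$
\end{tabular}
\end{center}
Consider the orbifold obtained from $\Sg$ by adding $(4g-4)m$ cone points of order $2$. Let $\cC$ be the space of $M$-conjugacy classes of representations of its fundamental group in $M\rtimes\langle\sigma\rangle$ which send the loops around the cone points to $M$-conjugates of $\sigma$, and which lift a fixed homomorphism to $\langle\sigma\rangle$ (see \S3.2). It has a Goldman form $\omega_\cC$, and its points have holonomies $h_i\in M$ along the $\delta_i$, defined up to conjugacy. For $\beta\in\Theta$ and $h\in M$, let $\kappa_\beta(h)$ be the logarithm of the spectral radius of $\Ad(h)\inv$ on the weight space $\fu_\beta$.

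\begin{mthm}\label{A}
There are a symplectic vector space $(I,\omega_I)$ of dimension $\dim\fg_\Theta-3r$, given by \eqref{eq:I} and \eqref{eq:omegaI}, and a homeomorphism $\big((l_i,\tau_i)_i,(x_j)_j,\chi\big)$ of $\cT$ onto the open subset of
$(\fa\times\fa)^{3g-3}\times I^{2g-2}\times\cC$ defined by
\begin{equation}\label{eq:dom}
\beta(l_i)>\kappa_\beta(h_i)\qquad(\beta\in\Theta,\ 1\le i\le 3g-3),
\end{equation}
such that
\begin{equation}\label{eq:main}
\omega=\sum_{i=1}^{3g-3}B(d\tau_i\wedge dl_i)+\sum_{j=1}^{2g-2}x_j^*\omega_I+\chi^*\omega_\cC .
\end{equation}
The element $\rho(\delta_i)$ is conjugate to $\exp(l_i)h_i$, translation of $\tau_i$ is twisting along $\delta_i$, and $x_j$ depends only on the restriction of $\rho$ to $\pi_1(P_j)$.
\end{mthm}

\begin{mcor}\label{B}
Let $G$ be split, of any type, and let $\fa^+$ be the open Weyl chamber. The Hitchin component is real analytically diffeomorphic to $(\fa^+\times\fa)^{3g-3}\times\bR^{(2g-2)(\dim G-3r)}$, by coordinates in which $l_i$ is the Jordan projection of $\rho(\delta_i)$ and
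\[
\omega=\sum_{i}B(d\tau_i\wedge dl_i)+\sum_{j}\ \sum_{k=1}^{(\dim G-3r)/2}dx'_{jk}\wedge dx''_{jk}.
\]
\end{mcor}

The inequalities \eqref{eq:dom} couple the factors, but a further change of coordinates removes them. Let $G_\Theta$ be the adjoint group of $\fg_\Theta$.

\begin{mthm}\label{C}
There are symplectomorphisms
\[
\cT\ \cong\ \big(\bR^{(2g-2)\dim\fg_\Theta},\omega_{\rm std}\big)\times(\cC,\omega_\cC)\ \cong\ \mathrm{Hit}(\Sg,G_\Theta)\times\cC .
\]
The form $\omega$ is exact on $\cT$ if and only if $\Theta=\Delta$. So in no other case does $\cT$ have global Darboux coordinates.
\end{mthm}

For instance, the space of maximal representations in a group of tube type and rank at least $2$ is symplectomorphic to the product of the Teichm\"uller space and a character variety of an orbifold with $4g-4$ cone points.

Global Darboux coordinates were found for $PSL_3(\bR)$ by Kim \cite{Kim} and Choi-Jung-Kim \cite{CJK}, and for $PSL_n(\bR)$ by Sun-Wienhard-Zhang \cite{SWZ} and Sun-Zhang \cite{SZ}. Bonahon-S\"ozen-Zeybek \cite{BSZ} computed the form for $PSL_n(\bR)$ in the coordinates of Bonahon and Dreyer. Strubel \cite{St} gave Fenchel-Nielsen coordinates for maximal representations in $Sp_{2n}(\bR)$. For surfaces with punctures, positive representations are parametrized in \cite{FG,AGRW,GRW}, and the Poisson structure for split groups is described in \cite{FG,GS}. For closed surfaces we know of no earlier Wolpert formula for a general split group, or for a positive structure with $\Theta\neq\Delta$.

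We borrow several ideas. The cell decomposition and the use of a standard cocycle come from \cite{Ka}. We replace a hexagon by a disc with cone points, carrying a cocycle with values in the normalizer of a Levi subgroup. This is a version of abelianization by spectral networks \cite{GMN,IM}, in particular of the partial abelianization of Kineider and Rogozinnikov \cite{KR}. Our calculus of $2$-forms is that of \cite{AMM}, in the form given by \v Severa \cite{Se}. The gluing argument in \S3.1 is close to those in \cite{FG,BD,FTWZ}. The decomposition in Theorem \ref{C} has the same shape as the Cayley correspondence for Higgs bundles \cite{BCGGO}. We use no Higgs bundles and do not compare the two maps.

In \S1 we collect facts on positivity. In \S2 we solve the cocycle condition on a hexagon, and in \S3 we construct the coordinates. In \S4 we show that passing to the Levi subgroup preserves the contribution of each face to $\omega$. Theorem \ref{A} and Corollary \ref{B} are proved in \S5, and Theorem \ref{C} in \S6.

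\medskip\noindent
{\bf Cocycles and families}: A cocycle on a cell complex assigns a group element $\rho(e)$ to each oriented edge, so that $\rho(e\inv)=\rho(e)\inv$ and the product around each face is $1$. It can be written $\rho(e)=\phi(v)\inv\phi(v')$ for $e$ running from $v$ to $v'$. Here the \emph{frames} $\phi(v)$ are indexed by the vertices of the universal cover and are equivariant under the holonomy. A gauge transformation replaces $\phi$ by $\phi b$, with $b$ a function on the vertices downstairs. The Goldman form \cite{G1} is $\omega(z',z'')=\langle B(z'\cup z''),[\Sg]\rangle$, and likewise for an orbifold.

The spaces $\cT$ and $\cC$ may be singular. All our maps, and their inverses, are locally induced by real analytic maps of cocycles, and an identity of $2$-forms is asserted on every smooth family of cocycles. On the smooth loci this is the usual meaning.

\section{Positive structures and adapted frames}

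Let $Q=LU$ and $Q^-=LU^-$ be opposite parabolic subgroups of type $\Theta$, fixing the flags $\fy,\fz\in G/Q$. The Levi part of $p\in Q$ is denoted by $\bar p$. Let $\fa$ be the split part of the center of $\mathrm{Lie}(L)$, and $A=\exp\fa$. Then $\Theta$ is a basis of $\fa^*$, and the weight spaces $\fu_\beta$, $\beta\in\Theta$, generate $\fu=\mathrm{Lie}(U)$. We use the following facts from \cite{GW}; for symmetric cones see also \cite{FK}.

\begin{itemize}
\item[(P1)] Each $\fu_\beta$ contains an open acute convex cone $c_\beta$, and $L$ permutes $\pm c_\beta$. If $\Theta=\Delta$, all $c_\beta$ are half-lines. Otherwise exactly one, $c_{\beta_*}$, is not, and it is an irreducible symmetric cone. The subgroup $L^+\subset L$ preserving all the cones is $A\times M$, where $M$ acts with determinant $\pm1$ on each $\fu_\beta$. It is transitive on $\prod c_\beta$. The stabilizer of a chosen point $(E_\beta)$ is a maximal compact subgroup $K$ of $M$. For $\Theta=\Delta$ the group $M$ is trivial.

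\item[(P2)] There are $\fsl_2$-triples $(E_\beta,H_\beta,F_\beta)$ with $H_\beta\in\fa$, which are Chevalley generators of a split simple algebra $\fg_\Theta$, with Weyl group $W$. The element $\dot s_\beta=\exp\frac\pi2(E_\beta-F_\beta)$ normalizes $L^+$ and acts on $\fa$ by the reflection $s_\beta$. It acts on $M$ trivially if $\beta\ne\beta_*$, and by the Cartan involution $\sigma$ with fixed group $K$ if $\beta=\beta_*$. Its square centralizes $L$.

\item[(P3)] Fix a reduced word $s_{\beta_1}\cdots s_{\beta_N}$ for the longest element $w_0\in W$, and let $m$ be the number of occurrences of $\beta_*$. The map $(Y_k)\mapsto\exp Y_1\cdots\exp Y_N$ is a diffeomorphism of $\prod_k c_{\beta_k}$ onto an open semigroup $\Up\subset U$. The sets $\Up\fz$ and $\Up\inv\fz$ are components of the set of flags transverse to both $\fz$ and $\fy$.

\item[(P4)] Call a tuple of flags \emph{positive} if it is a $G$-translate of
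$(\fz,u_1\fz,u_1u_2\fz,\dots,u_1\cdots u_n\fz,\fy)$ with all $u_k\in\Up$. Positivity is preserved by cyclic permutations and by passing to subtuples. The principal $PSL_2(\bR)$ of $\fg_\Theta$ defines a positive map $\bR P^1\to G/Q$ with $0\mapsto\fz$, $\infty\mapsto\fy$ and $1\mapsto\Up\fz$.
\end{itemize}
A map from a subset of an oriented circle is positive if it sends cyclically ordered tuples to positive ones. A representation $\rho$ is positive if there is a $\rho$-equivariant positive map on a non-empty invariant subset of $\pa\Gamma$. We also need the following result of \cite{GLW}; see also \cite{FTWZ}.
\begin{itemize}
\item[(P5)] A positive representation is $\Theta$-Anosov. Any equivariant positive map is a restriction of its boundary map $\xi_\rho$, which is positive on all of $\pa\Gamma$. The flag $\xi_\rho(\gamma^+)$ is the attracting flag of $\rho(\gamma)$.
\end{itemize}
The references allow all choices of signs $\pm c_\beta$. Our positive tuples form the connected component of theirs which meets the principal circle, so (P4) and (P5) persist. The other choices are images of ours under automorphisms of $\fg$, so nothing is lost.

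Put $J=\dot s_{\beta_1}\cdots\dot s_{\beta_N}$. It is the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in the principal $PSL_2(\bR)$. Indeed, both elements send $E_\beta$ to $-F_{-w_0\beta}$, so they differ by a central element of the subgroup generated by $\fg_\Theta$. Such an element is trivial in $G$, because all weights of $\fa$ on $\fg$ lie in $\mathbb Z\Theta$. Hence
\begin{equation}\label{eq:J}
J^2=1,\qquad J\fz=\fy,\qquad J\Up\fz=\Up\inv\fz .
\end{equation}
For the last equality, both sides are components as in (P3), and both contain the point $-1$ of the principal circle.

Let $Q^+=UL^+$. We call $p\in Q^+$ \emph{expanding} if all eigenvalues of $\Ad(\bar p)$ on $\fu$ have modulus $>1$, that is, if $\fy$ is an attracting flag of $p$. Since the $\fu_\beta$ generate $\fu$,
\begin{equation}\label{eq:exp}
\exp(l)h\ \ (l\in\fa,\ h\in M)\ \text{ is expanding}\iff\beta(l)>\kappa_\beta(h)\ \text{ for all }\beta\in\Theta .
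\end{equation}

\begin{lem}\label{lem:conj}
If $\ell\in L^+$ is expanding, then each $p\in U\ell$ equals $u\ell u\inv$ for a unique $u\in U$, which depends analytically on $p$ and $\ell$.
\end{lem}
\begin{proof}
The map $1-\Ad(\ell)$ is invertible on each quotient of the lower central series of $\fu$. So one solves for $u$ step by step along this series.
\end{proof}

Let $\Lambda$ be a subset of the circle with at least three points, $\xi:\Lambda\to G/Q$ a map, and $\alpha\in\Lambda$. The set $\Lambda\setminus\{\alpha\}$ is linearly ordered. We say that $\phi\in G$ is \emph{adapted at} $\alpha$ if $\xi(\alpha)=\phi\fy$, if $\xi(\zeta)=\phi\,u(\zeta)\fz$ with $u(\zeta)\in U$ for $\zeta\neq\alpha$, and if
\begin{equation}\label{eq:incr}
u(\zeta)\inv u(\zeta')\in\Up\quad\text{for all }\zeta<\zeta' .
\end{equation}
By (P4), if an adapted element exists, then $\xi$ is positive.

\begin{lem}\label{lem:adapt}
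{\rm (1)} If $\xi$ is positive, the elements adapted at $\alpha$ form a single coset $\phi Q^+$. An element with $\phi\fy=\xi(\alpha)$ is adapted as soon as \eqref{eq:incr} holds for one pair.

{\rm (2)} If $\phi$ is adapted at $\alpha$ and $\phi\fz=\xi(\alpha')$, then $\phi J$ is adapted at $\alpha'$.

{\rm (3)} Let $\Lambda_1,\Lambda_2$ be the intersections of $\Lambda$ with the two closed arcs bounded by $\alpha,\alpha'\in\Lambda$. Suppose that $\xi$ is positive on $\Lambda_1$, on $\Lambda_2$, and on one quadruple $\{\alpha,\alpha',\zeta_1,\zeta_2\}$ with $\zeta_k\in\Lambda_k\setminus\{\alpha,\alpha'\}$. Then $\xi$ is positive.
\end{lem}
\begin{proof}
(1) Replacing $\phi$ by $\phi p$, $p\in Q$, conjugates the elements in \eqref{eq:incr} by $\bar p$. If $\bar p\in L^+$, this preserves $\Up$. Otherwise it moves $\Up$ off itself, since the abelianization $U\to\bigoplus\fu_\beta$ maps $\Up$ into $\prod c_\beta$. For finite $\Lambda$ an adapted element exists by (P4), and the claim follows. For infinite $\Lambda$, apply the finite case to all finite subsets containing $\alpha$ and a fixed pair.

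(2) Take a third point $\zeta$. By \eqref{eq:J}, $\phi J$ satisfies \eqref{eq:incr} for the pair $\{\zeta,\alpha\}$ in $\Lambda\setminus\{\alpha'\}$. Apply (1).

(3) By (1), an element adapted at $\alpha$ for the quadruple is adapted for $\Lambda_1$ and for $\Lambda_2$. The remaining cases of \eqref{eq:incr} have $\zeta<\alpha'<\zeta'$, and follow since $\Up$ is a semigroup.
\end{proof}

\section{The standard cocycle on a pair of pants}

As in \cite{Ka}, three \emph{seams} cut a pair of pants $P$ into two hexagons $D^+,D^-$, and cut each boundary circle $\pa_0P,\pa_1P,\pa_2P$ into two \emph{arcs}. We orient each arc so that it runs clockwise around its hexagon. The base vertex of a hexagon is the initial vertex of its arc on $\pa_0P$. A cocycle on $P$ is \emph{standard} if it takes the value $J$ on the seams and values in $\Up L^+$ on the arcs. If $p_0,p_1,p_2$ are the values on the arcs of a hexagon, read clockwise from the base vertex, the cocycle condition is
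\begin{equation}\label{eq:hex}
p_0Jp_1Jp_2J=1 .
\end{equation}

For $Y=\Ad(\ell)E_\beta\in c_\beta$ with $\ell\in L^+$, put $n(Y)=\ell\dot s_\beta\ell\inv$. This is well defined, since an element of $L^+$ fixing $E_\beta$ fixes $H_\beta$, and hence $F_\beta$. If $Y=e^t\Ad(h)E_\beta$ with $t\in\bR$ and $h\in M$, then
\begin{equation}\label{eq:n}
n(Y)=\exp(tH_\beta)\,h\dot s_\beta h\inv .
\end{equation}
In $SL_2(\bR)$ one checks $\exp E_\beta=\exp(F_\beta)\dot s_\beta\exp(F_\beta)$. Conjugating by $\ell$ gives
\begin{equation}\label{eq:sl2}
\exp Y=z\,n(Y)\,z,\qquad z=\ell\exp(F_\beta)\ell\inv\in U^- .
\end{equation}

\begin{lem}\label{lem:bruhat}
For $Y_k\in c_{\beta_k}$ we have
$\exp Y_1\cdots\exp Y_N=y\,n(Y_1)\cdots n(Y_N)\,y'$,
where $y,y'\in U^-$ depend analytically on the $Y_k$.
\end{lem}
\begin{proof}
Suppose that $\exp Y_1\cdots\exp Y_{k-1}=yny'$ with $n=n(Y_1)\cdots n(Y_{k-1})$, and write $\exp Y_k=zn_kz$ as in \eqref{eq:sl2}. Factor $y'z=z_1z_2$, where $z_1$ involves only weights that are negative multiples of $\beta_k$, and $z_2$ only the other negative weights. The word is reduced, so $s_{\beta_1}\cdots s_{\beta_{k-1}}\beta_k$ is positive and $nz_1n\inv\in U^-$. The reflection $s_{\beta_k}$ permutes the other negative weights, so $n_k\inv z_2n_k\in U^-$. Thus
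\begin{equation}\label{eq:step}
yny'\cdot zn_kz=y(nz_1n\inv)\cdot nn_k\cdot(n_k\inv z_2n_k)z ,
\end{equation}
which is the induction step.
\end{proof}

\begin{prop}\label{prop:hex}
Write $p_0=\exp Y_1\cdots\exp Y_N\cdot\bar p_0$. The map $(p_0,p_1,p_2)\mapsto(Y_1,\dots,Y_N,\bar p_0,\bar p_1,\bar p_2)$ is a bijection, analytic in both directions, from the solutions of \eqref{eq:hex} in $(\Up L^+)^3$ to the solutions in $\prod_k c_{\beta_k}\times(L^+)^3$ of
\begin{equation}\label{eq:levihex}
n(Y_1)\cdots n(Y_N)\,\bar p_0J\bar p_1J\bar p_2J=1 .
\end{equation}
\end{prop}
\begin{proof}
At first let $p_1,p_2$ be arbitrary elements of $Q^+$. Put $r_k=Jp_kJ\in Q^-$ and $n=n(Y_1)\cdots n(Y_N)\in L^+J$. By Lemma \ref{lem:bruhat}, \eqref{eq:hex} reads $yny'\bar p_0r_1Jr_2=1$, or
\[
(r_2y)\,n\,(y'\bar p_0r_1)=J .
\]
The product map $U^-\times LJ\times U^-\to G$ is injective. So this equation is equivalent to \eqref{eq:levihex} together with
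\begin{equation}\label{eq:unip}
r_2y=J\bar p_2J,\qquad y'\bar p_0r_1=\bar p_0J\bar p_1J .
\end{equation}
For each solution of \eqref{eq:levihex}, the equations \eqref{eq:unip} determine unique $p_1,p_2\in Q^+$ with the given Levi parts.

It remains to show that they lie in $\Up L^+$. The triple $(\fz,p_0\fz,\fy)$ is positive, and $p_0$ is adapted at its last point. By Lemma \ref{lem:adapt}(2), $p_0J$ is adapted at the middle point. We have $p_0J\fz=\fy$, and $p_0Jp_1\fz=\fz$ by \eqref{eq:hex}. In the order seen from the middle point, $\fy$ precedes $\fz$. So \eqref{eq:incr} gives $p_1\in\Up L^+$. Since \eqref{eq:hex} is cyclically symmetric, the same argument then applies to $p_2$.
\end{proof}

\section{The Fenchel-Nielsen coordinates}

Thicken each $\delta_i$ to an annulus. Join the two vertices on its left side to those on its right side by two disjoint \emph{rungs}, oriented from left to right. This gives the cell decomposition $\SP$ of \cite{Ka}, with $4g-4$ hexagons and $6g-6$ squares. The arcs on the right side of $\delta_i$ are oriented along $\delta_i$, and those on the left side against it. We denote the values of a cocycle on the rungs by $q_0,q_1$. Its values on the left and right arcs, all read along $\delta_i$ starting from the rung $q_0$, are denoted by $p'_0,p'_1$ and $p''_0,p''_1$. The clockwise boundary words of the two squares are
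\begin{equation}\label{eq:sq}
p_0'\,q_1\,(p_0'')\inv q_0\inv,\qquad p_1'\,q_0\,(p_1'')\inv q_1\inv .
\end{equation}

\begin{dfn}
A cocycle on $\SP$ is \emph{standard} if it is standard on each $P_j$, its values on the rungs lie in $Q^+$, and $p_0'p_1'$ is expanding for each $\delta_i$.
\end{dfn}

Each vertex $v$ lies on exactly one seam, whose other end we call $v^*$. Standard cocycles are preserved by the group $\mathcal G$ of $L^+$-valued gauge transformations $b$ with $b(v^*)=Jb(v)J$.

\subsection{Standard cocycles and positive representations}

\begin{thm}\label{thm:std}
Holonomy induces a homeomorphism $\{\text{standard cocycles}\}/\mathcal G\to\cT$.
\end{thm}
\begin{proof}
Fix a hyperbolic metric in which the $\delta_i$ are geodesics. A vertex $v$ of the universal cover lies on a lift of one annulus. Let $\alpha(v)\in\pa\Gamma$ be the forward endpoint of the corresponding lift of $\delta_i$. When $v$ moves along an oriented arc, $\alpha(v)$ stays fixed and $\alpha(v^*)$ increases in $\pa\Gamma\setminus\{\alpha(v)\}$. One sees this in the upper half plane with $\alpha(v)=\infty$.

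\emph{Step 1: a positive representation has a standard cocycle.} Call $\phi\in G$ a \emph{positive frame} at $v$ if it is adapted to $\xi_\rho$ at $\alpha(v)$ and $\phi\fz=\xi_\rho(\alpha(v^*))$. By Lemma \ref{lem:adapt}(1), the positive frames at $v$ form a coset of $L^+$. By Lemma \ref{lem:adapt}(2), we may choose them equivariantly with $\phi(v^*)=\phi(v)J$, and this choice is unique up to $\mathcal G$. The resulting cocycle has values in $Q^+$ on the rungs by Lemma \ref{lem:adapt}(1), and in $\Up L^+$ on the arcs by \eqref{eq:incr}. It is expanding along each $\delta_i$ by (P5). The flags involved are attracting flags, so the frames can locally be chosen to depend analytically on $\rho$.

\emph{Step 2: positivity on stars.} Conversely, take a standard cocycle with frames $\phi$ and holonomy $\rho$. Let $\Lambda$ be the set of endpoints of lifts of the $\delta_i$. Consider such a lift, with forward and backward endpoints $\alpha,\alpha^-$, and let $\delta$ be the generator of its stabilizer with attracting point $\alpha$. Let $\xi(\alpha)$ and $\xi(\alpha^-)$ be the attracting and repelling flags of $\rho(\delta)$. This defines an equivariant map $\xi$ on $\Lambda$, with
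\[
\xi(\alpha(v))=\phi(v)\fy,\qquad \xi(\alpha(v^*))=\phi(v)\fz .
\]
The \emph{star} of $\alpha$ consists of $\alpha$, $\alpha^-$ and the points $\alpha(v^*)$ with $\alpha(v)=\alpha$. We claim that $\xi$ is positive on it.

By Lemma \ref{lem:conj}, after a translation by $G$ we may assume that $\phi$ has values in $Q^+$ on the lifted annulus, and that $\rho(\delta)=\ell\in L^+$. Then $\xi(\alpha)=\fy$ and $\xi(\alpha^-)=\fz$. Let $v_n$, $n\in\mathbb Z$, be the vertices on the right side, numbered along $\delta$, and write $\phi(v_n)\in u_nL^+$ with $u_n\in U$. Then
\[
\xi(\alpha(v_n^*))=u_n\fz,\qquad u_n\inv u_{n+1}\in\Up,\qquad u_{n+2}=\ell u_n\ell\inv .
\]
As $\ell$ is expanding, $u_k\to1$ when $k\to-\infty$. Hence $u_{n-1}=\lim_k u_k\inv u_{n-1}$ lies in the closure of $\Up$. Since $\Up$ is an open semigroup, $u_n\in\overline{\Up}\,\Up\subset\Up$. On the left side the arcs run against $\delta$, and the same argument gives elements $u_n'$ with $(u'_{n+1})\inv u_n'\in\Up$ and $(u_n')\inv\in\Up$. So the identity is adapted at $\alpha$ for the star, and the claim follows.

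\emph{Step 3: positivity on $\Lambda$.} Let $\tilde P$ be a lift of a pair of pants. The geodesics from $\alpha(v)$ to $\alpha(v^*)$, one for each seam of $\tilde P$, form the usual spiralling ideal triangulation of $\tilde P$, with one triangle for each hexagon. The vertices of two adjacent triangles lie in the star of a common vertex. By Lemma \ref{lem:adapt}(3) and induction, $\xi$ is positive on the vertices of any polygon $\Pi$ made of finitely many triangles.

If $\alpha$ is a vertex of $\Pi$, then $\alpha^-$ lies behind a side of $\Pi$ ending at $\alpha$. Given finitely many such points $\alpha^-$, we can enlarge $\Pi$ so that they lie behind different sides. We add them one at a time by Lemma \ref{lem:adapt}(3), using a quadruple in the star of $\alpha$. Thus $\xi$ is positive on the set of endpoints of all boundary lines of $\tilde P$.

Finally, the lifted pairs of pants form a tree. We apply Lemma \ref{lem:adapt}(3) across each common boundary line $(\alpha^-,\alpha)$, again with a quadruple in the star of $\alpha$. Induction over finite subtrees shows that $\xi$ is positive on $\Lambda$.

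So $\rho$ is positive, and $\xi$ is a restriction of $\xi_\rho$ by (P5). By Step 2 and Lemma \ref{lem:adapt}(1), the $\phi(v)$ are positive frames. Hence the given cocycle is one of those constructed in Step 1.
\end{proof}

\subsection{Reduction to the Levi subgroup}

A \emph{Levi cocycle} assigns $J$ to each seam, an element of $L^+$ to each arc and rung, and a point of $\prod_kc_{\beta_k}$ to each hexagon, so that \eqref{eq:levihex} holds and the words \eqref{eq:sq} equal $1$. It is \emph{expanding} if its value along every $\delta_i$ is expanding.

\begin{prop}\label{prop:levi}
Taking Levi parts and the parameters $Y_k$ is a $\mathcal G$-equivariant bijection, analytic in both directions, from standard cocycles to expanding Levi cocycles.
\end{prop}
\begin{proof}
Proposition \ref{prop:hex} recovers the values on the arcs. Put $p'=p_0'p_1'$ and $p''=p_0''p_1''$. The square relations say that $p'q_0=q_0p''$ and $q_1=(p_0')\inv q_0p_0''$. By Lemma \ref{lem:conj}, write $p'=u'\bar p'(u')\inv$ and $p''=u''\bar p''(u'')\inv$. The same lemma shows that $q_0=u'\bar q_0(u'')\inv$ is the only solution with the given Levi part.
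\end{proof}

Let $\cO_n$ be the orbifold with $n$ cone points of order $2$ in each hexagon. Draw loops $\nu_1,\dots,\nu_n$ around them from the base vertex. What remains of the hexagon is a face whose boundary word is $\nu_1\cdots\nu_n$ followed by the old one.

Let $\tilde W$ be the group generated by the $\dot s_\beta$. We regard the values of a Levi cocycle, including the $n(Y_k)$, as elements of $L^+\rtimes\tilde W$. By (P2) this group maps to $\fa\rtimes W$ and to $M\rtimes\langle\sigma\rangle$. The word \eqref{eq:levihex} lies in $L^+=A\times M$, because $J^4=1$, so it is trivial exactly when both of its images are. By \eqref{eq:n}, a point $Y_k\in c_{\beta_k}$ amounts to a real number $t_k$, together with an $M$-conjugate of $\sigma$ if $\beta_k=\beta_*$. Hence a Levi cocycle is a pair of two independent objects.
\begin{itemize}
\item The \emph{$M$-part} is a cocycle on $\cO_m$ with values in $M\rtimes\langle\sigma\rangle$. It takes the value $\sigma^m$ on the seams, values in $M$ on the arcs and rungs, and $M$-conjugates of $\sigma$ on the loops. The space of these modulo gauge is the space $\cC$ of the introduction, and this description specifies the homomorphism to $\langle\sigma\rangle$. We write $\chi\in\cC$ for the class of the $M$-part, and $h_i$ for its value $p_0'p_1'$.
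\item The \emph{$\fa$-part} is a cocycle on $\cO_N$ with values in $\fa\rtimes W$ and fixed image in $W$. Its classes modulo gauge form the twisted cohomology group $V=H^1(\cO_N;\fa)$. We write $l_i\in\fa$ for its value along $\delta_i$.
\end{itemize}
The group $\mathcal G$ splits in the same way. By Theorem \ref{thm:std}, Proposition \ref{prop:levi} and \eqref{eq:exp}, we obtain a homeomorphism
\begin{equation}\label{eq:VC}
\cT\ \cong\ \{\text{points of }V\times\cC\text{ satisfying \eqref{eq:dom}}\}.
\end{equation}

\subsection{Linear coordinates}

Let $\eta_k=s_{\beta_1}\cdots s_{\beta_{k-1}}(H_{\beta_k})$. These are the positive coroots of $\fg_\Theta$, and they span $\fa$. If $a_0,a_1,a_2\in\fa$ are the values of the $\fa$-part on the arcs of a hexagon, then \eqref{eq:levihex} becomes
\begin{equation}\label{eq:abhex}
\textstyle\sum_kt_k\eta_k+w_0a_0+a_1+w_0a_2=0 .
\end{equation}
On a pair of pants $P$, let $t^\pm\in\bR^N$ be the parameters of $D^\pm$, and let $\lambda_k\in\fa$ be the sum of the values on the two arcs of $\pa_kP$. Let $S\subset\{1,\dots,N\}$ be the set of the $r$ positions at which a letter occurs for the first time in $(\beta_1,\dots,\beta_N)$. We normalize the $\fa$-part as follows:
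\begin{quote}
$t_k^+=0$ for $k\in S$; the two arcs of $\pa_1P$ have equal values; the two arcs of $\pa_2P$ have equal values.
\end{quote}
A gauge transformation is one vector of $\fa$ for each seam. It changes $t_k^+$ by $-\beta_k(b)$, where $b$ is its value at the base vertex of $D^+$. So the first condition fixes the gauge on one seam, and the other two conditions then fix it on the remaining seams. Thus each gauge class has exactly one normalized member.

Let $Z$ be the vector space of normalized $\fa$-parts on $P$. The equations \eqref{eq:abhex} determine the values on the arcs of $\pa_0P$, so $\dim Z=(N-r)+N+2r$. The map $\lambda=(\lambda_0,\lambda_1,\lambda_2):Z\to\fa^3$ is onto, since the $\eta_k$ span $\fa$. Its kernel is
\begin{equation}\label{eq:I}
I=\Big\{(t^+,t^-)\in\bR^N\times\bR^N\ ;\ t_k^+=0\ (k\in S),\ \ \textstyle\sum_k(t_k^++t_k^-)\eta_k=0\Big\},
\end{equation}
of dimension $2N-2r=\dim\fg_\Theta-3r$.

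In an annulus, the $\fa$-part of $q_1-q_0$ is determined by the arcs, while that of $\frac12(q_0+q_1)$ is free. We call the latter $\tau_i^0$. So a point of $V$ consists of vectors $\tau_i^0\in\fa$ and $z_j\in Z$, subject to the condition that the relevant $\lambda_k$ equals $l_i$ on the right side of $\delta_i$ and $-l_i$ on its left side.

\section{The first variation of the standard cocycle}

For smooth $G$-valued functions $g,h$ on a parameter manifold, define the $2$-form
\[
(g\,|\,h)=-\tfrac12B(g\inv dg\wedge dh\,h\inv).
\]
One checks that $(g|h)+(gh|k)=(g|hk)+(h|k)$ and $(g|g\inv)=0$. So the pairs $(g,\vartheta)$, with $\vartheta$ a $2$-form, make up a group under
\[
(g,\vartheta)(h,\vartheta')=(gh,\vartheta+\vartheta'+(g|h)),
\]
and the elements $(1,\vartheta)$ are central. Put $\hat g=(g,0)$, so that $\hat g\inv=\widehat{g\inv}$. Since $\fu$ is orthogonal to $\mathrm{Lie}(Q)$, we have the following rule.
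\begin{itemize}
\item[(R)] We have $\hat g\hat h=\widehat{gh}$ if one of $g,h$ is constant, or if one has values in $U$ and the other in $Q$, or if one has values in $U^-$ and the other in $Q^-$.
\end{itemize}
Given a family of cocycles and a face $D$ with clockwise boundary values $g_1,\dots,g_n$, define $\Omega(D)$ by $\hat g_1\cdots\hat g_n=(1,\Omega(D))$. This does not depend on the initial vertex.

\begin{lem}\label{lem:faces}
On $\Sg$, and on $\cO_n$, the Goldman form is $\sum_D\Omega(D)$.
\end{lem}
\begin{proof}
The first variation of a cocycle is $z(e)=\dot\rho(e)\rho(e)\inv$. On two tangent vectors, $(\rho(e)|\rho(e'))$ takes the value
\[
-\tfrac12\Big(B\big(z'(e),\Ad\rho(e)z''(e')\big)-B\big(z''(e),\Ad\rho(e)z'(e')\big)\Big).
\]
This is the value of $-\frac12B(z'\cup z''-z''\cup z')$ on the simplex $[e|e']$ of the bar complex, and that cocycle is cohomologous to $-B(z'\cup z'')$. The chain $\sum_D\sum_k[e_1\cdots e_{k-1}|e_k]$ triangulates the faces clockwise. It becomes a cycle representing minus the fundamental class after we subtract $[e|e\inv]$ for each edge, and $\frac12[\nu|\nu]$ for each loop around a cone point. These terms contribute nothing, since $(g|g\inv)=0$.
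\end{proof}

The next proposition is the main point of the paper.

\begin{prop}\label{prop:key}
For a family of standard cocycles, each face has the same form $\Omega(D)$ as for the associated Levi cocycles. For a hexagon this means
\[
\hat p_0\hat J\hat p_1\hat J\hat p_2\hat J=\widehat{n(Y_1)}\cdots\widehat{n(Y_N)}\ \hat{\bar p}_0\hat J\hat{\bar p}_1\hat J\hat{\bar p}_2\hat J .
\]
\end{prop}
\begin{proof}
If $p,p'$ have values in $Q$, then $(p|p')=(\bar p|\bar p')$. This settles the squares. For a hexagon, we show that the computations of \S2 remain true with hats.

We first note a consequence of (R). If $n$ has values in $L^+\dot w$ for some $\dot w\in\tilde W$, and if $y$ and $nyn\inv$ both have values in $U^-$, then
\begin{equation}\label{eq:hatconj}
\hat n\hat y\hat n\inv=\widehat{nyn\inv}.
\end{equation}

Locally write $Y=\Ad(\ell)E_\beta$ with $\ell$ smooth, and put $n=n(Y)$. The two elements $\hat\ell\,\hat{\dot s}_\beta\,\hat\ell\inv$ and $\hat n$ lie over $n$. Both have square $(\dot s_\beta^2,0)$, by (R), because $n^2=\dot s_\beta^2$ is constant and commutes with $\ell$. They differ by a central element $(1,\vartheta)$ with $2\vartheta=0$, so they are equal. Therefore, by (R),
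\[
\widehat{\exp Y}=\hat\ell\ \widehat{\exp E_\beta}\ \hat\ell\inv=\hat z\,\hat n\,\hat z ,
\]
which is \eqref{eq:sl2} with hats. The step \eqref{eq:step} uses only products in $U^-$ and conjugations as in \eqref{eq:hatconj}. Hence
\[
\hat p_0=\hat y\,\tilde n\,\hat y'\,\hat{\bar p}_0,\qquad\text{where }\tilde n=\widehat{n(Y_1)}\cdots\widehat{n(Y_N)} .
\]
The left-hand side of the assertion is thus $\hat y\tilde n\hat y'\hat{\bar p}_0\hat r_1\hat J\hat r_2$. By (R) and \eqref{eq:unip},
\[
\hat r_2\hat y=\hat J\hat{\bar p}_2\hat J,\qquad\hat y'\hat{\bar p}_0\hat r_1=\hat{\bar p}_0\hat J\hat{\bar p}_1\hat J .
\]
For the second equality, first move $\hat y'$ past $\hat{\bar p}_0$. A central product is unchanged by cyclic permutation of its factors, so we may move $\hat y$ to the end. Substituting the two equalities gives the assertion.
\end{proof}

\section{The Goldman symplectic form}

We now prove Theorem \ref{A}. The subspaces $\fa$ and $\fm$ are $B$-orthogonal and $\tilde W$-invariant. So, for functions with values in $L^+\rtimes\tilde W$, the form $(g|h)$ is the sum of the corresponding forms for $\fa\rtimes W$ and $M\rtimes\langle\sigma\rangle$. By Lemma \ref{lem:faces} and Proposition \ref{prop:key}, under \eqref{eq:VC} we have
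\begin{equation}\label{eq:split}
\omega=\omega_V+\chi^*\omega_\cC ,
\end{equation}
where $\omega_V$ is the cup product on $V=H^1(\cO_N;\fa)$. The form $\omega_V$ is non-degenerate, by Poincar\'e duality on a finite Galois cover of $\cO_N$ by a surface.

We compute $\omega_V$ face by face. Write $\langle a,b\rangle=B(da\wedge db)$, which is antisymmetric. A face with word $(a_1,w_1)\cdots(a_n,w_n)$ in $\fa\rtimes W$ contributes
\begin{equation}\label{eq:ab}
-\tfrac12\sum_{j<k}\langle b_j,b_k\rangle,\qquad b_k=w_1\cdots w_{k-1}a_k,\qquad \sum_k b_k=0 .
\end{equation}

\begin{lem}\label{lem:ann}
The two squares along $\delta_i$ contribute $\langle\tau_i^0,l_i\rangle$ to $\omega_V$.
\end{lem}
\begin{proof}
For $n=4$, \eqref{eq:ab} equals $-\frac12(\langle b_1,b_2\rangle+\langle b_3,b_4\rangle)$. We use the letters of \eqref{eq:sq} for the $\fa$-parts. The two squares give
\[
\tfrac12\big(\langle q_1,p_0'\rangle+\langle q_0,p_0''\rangle+\langle q_0,p_1'\rangle+\langle q_1,p_1''\rangle\big)
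=\tfrac12\langle q_0+q_1,l_i\rangle+\tfrac12\langle q_1-q_0,p_0'-p_0''\rangle ,
\]
since $p_0'+p_1'=p_0''+p_1''=l_i$. The last term vanishes, because $q_1-q_0=p_0''-p_0'$.
\end{proof}

By \eqref{eq:abhex} and \eqref{eq:ab}, a hexagon contributes
\begin{equation}\label{eq:hexform}
-\tfrac12\Big(\sum_{j<k}B(\eta_j,\eta_k)\,dt_j\wedge dt_k+\langle w_0a_0,a_1\rangle+\langle a_0,a_2\rangle+\langle a_1,w_0a_2\rangle\Big).
\end{equation}
Let $\Omega_P$ be the constant form on $Z$ obtained by adding \eqref{eq:hexform} for $D^+$ and $D^-$. Then
\begin{equation}\label{eq:raw}
\omega_V=\sum_i\langle\tau_i^0,l_i\rangle+\sum_jz_j^*\Omega_P .
\end{equation}
On $I$ we have $a_1=a_2=0$ in both hexagons, so $\Omega_P$ restricts to
\begin{equation}\label{eq:omegaI}
\omega_I=-\tfrac12\sum_{j<k}B(\eta_j,\eta_k)\big(dt_j^+\wedge dt_k^++dt_j^-\wedge dt_k^-\big).
\end{equation}

\begin{lem}
The form $\omega_I$ is non-degenerate.
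\end{lem}
\begin{proof}
Let $z\in I$ be orthogonal to $I$. Then $\Omega_P(z,\cdot)$ factors through $\lambda$. Consider the vector of $V$ with $z_1=z$ and $z_j=0$ for $j\neq1$. All its $l_i$ vanish, so by \eqref{eq:raw} its pairing with $V$ is a linear function of the $l_i$. We can choose its components $\tau_i^0$ to cancel this function. It is then a null vector of $\omega_V$, and so $z=0$.
\end{proof}

It follows that $Z=I\oplus I^\perp$ with respect to $\Omega_P$, and that $\lambda$ maps $I^\perp$ isomorphically onto $\fa^3$. Let $x:Z\to I$ be the projection. Every constant $2$-form on $\fa^3$ can be written as $\sum_k\langle\mu_k,\lambda_k\rangle$, with $\mu_k\in\fa$ linear in $\lambda$. Hence
\[
\Omega_P=x^*\omega_I+\sum_{k=0}^2\langle\mu_k,\lambda_k\rangle .
\]
Put $x_j=x(z_j)$ and $\tau_i=\tau_i^0+\mu_i''-\mu_i'$, where $\mu_i'$ and $\mu_i''$ are the vectors $\mu_k$ of the boundary circles on the left and on the right of $\delta_i$. Then $(l_i,\tau_i,x_j)$ is a linear isomorphism of $V$ onto $(\fa\times\fa)^{3g-3}\times I^{2g-2}$, and \eqref{eq:split} and \eqref{eq:raw} give \eqref{eq:main}.

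It remains to interpret the coordinates. By Lemma \ref{lem:conj}, $\rho(\delta_i)$ is conjugate to $\exp(l_i)h_i$. In the notation of Proposition \ref{prop:levi}, adding $X\in\fa$ to $\tau_i$ multiplies $q_0$ on the left by $u'\exp(X)(u')\inv$, which centralizes $p'$, and leaves the pairs of pants unchanged. This is the twist deformation of \cite{G2}. The positive frames on $P_j$ are determined by attracting flags of elements of $\pi_1(P_j)$, so $x_j$ depends only on the restriction of $\rho$. This proves Theorem \ref{A}.\qed

\begin{proof}[Proof of Corollary \ref{B}]
For $\Theta=\Delta$, the space $\cC$ is a point and \eqref{eq:dom} says that $l_i\in\fa^+$. So $\cT$ is connected. It is open and closed in the character variety \cite{FG,GLW,BGLPW} and contains the principal Fuchsian representations, so it is the Hitchin component. Now choose a symplectic basis of $I$.
\end{proof}

\begin{rem}
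Let $G=PSL_2(\bR)$ with the trace form, and identify $\fa$ with $\bR$ by the simple root. Then $I=0$, $l_i$ is the geodesic length, and $\omega=\frac12\sum d\tau_i\wedge dl_i$. Our $\tau_i$ differs from the classical twist by a function of the lengths. The locus where the classical twists vanish is fixed by an orientation-reversing mapping class, so it is Lagrangian, and the difference does not change the sum. Since $\omega_{\rm WP}=2\omega$ \cite[\S6]{Ka}, we recover \eqref{eq:W}.

For $PSL_3(\bR)$ with the trace form and the word $s_1s_2s_1$, the space $I$ consists of the pairs $t^+=(0,0,x')$, $t^-=(x'',-x'',x''-x')$, and \eqref{eq:omegaI} gives $\omega_I=dx'\wedge dx''$.
\end{rem}

\section{The symplectic splitting}

To prove Theorem \ref{C} we need Goldman's twist formula \cite{G2} in a version where the twist varies with the parameters.

\begin{lem}\label{lem:twist}
Take a family of $M$-parts, and smooth $\fm$-valued functions $X_i$ with $\Ad(h_i)X_i=X_i$. Along each $\delta_i$, replace $q_0$ by $\exp(X_i)q_0$ and redefine $q_1$ by the square relations. Then $\omega_\cC$ changes by $\sum_i d\,B(X_i,h_i\inv dh_i)$.
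\end{lem}
\begin{proof}
Only the squares change. We drop the index $i$. Eliminating $q_1$ from \eqref{eq:sq} shows that the two squares together contribute the central element $\hat p_0'\hat p_1'\,\hat q_0\,(\hat p_0''\hat p_1'')\inv\hat q_0\inv$. If $z$ commutes with $h$, replacing $q_0$ by $zq_0$ multiplies this element by
\[
\hat h\hat z\hat h\inv\hat z\inv=\big(1,(h|z)-(z|h)\big).
\]
This commutator is multiplicative in $z$. So for $z=\exp(tX)$ the $2$-form is linear in $t$. Differentiating at $t=0$, we find that its value for $t=1$ is $\frac12B(dX\wedge(\theta+\theta'))$, where $\theta=h\inv dh$ and $\theta'=dh\,h\inv$.

Since $\Ad(h)X=X$, we have $B(X,\theta)=B(X,\theta')$. By the Maurer-Cartan equations we also have $B(X,d\theta)=-B(X,d\theta')$. Hence $2\,dB(X,\theta)=B(dX\wedge(\theta+\theta'))$.
\end{proof}

The function $\kappa=\kappa_{\beta_*}$ is not smooth, so we cannot simply subtract it from the length. We use the following substitute.

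\begin{lem}\label{lem:psi}
There is a real analytic function $\psi(c,h)$ on $\bR\times M$, invariant under conjugation of $h$, such that $\pa_c\psi>0$ and $\psi(\cdot,h)$ maps $\bR$ onto $(\kappa(h),\infty)$.
\end{lem}
\begin{proof}
Let $T$ be $\Ad(h)\inv$ acting on $\fu_{\beta_*}$. For $l>\kappa(h)$ put
\[
\Phi(l,h)=-\log\det(1-e^{-2l}\,T\otimes T)=\sum_{n\ge1}\tfrac1n\,e^{-2nl}(\operatorname{tr}T^n)^2 .
\]
As $T$ is not nilpotent, some term is non-zero. So $\Phi>0$ and $\pa_l\Phi<0$, and $\Phi\to0$ as $l\to\infty$. If $\mu$ is an eigenvalue of $T$ of largest modulus, then $\mu\bar\mu=e^{2\kappa(h)}$ is an eigenvalue of $T\otimes T$. So $\Phi\to\infty$ as $l\to\kappa(h)$. Define $\psi$ by $\Phi(\psi(c,h),h)=e^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Write $B(d\tau_i\wedge dl_i)=\sum_\beta d\tau_{i\beta}\wedge dl_{i\beta}$, where $l_{i\beta}=\beta(l_i)$ and the $\tau_{i\beta}$ are the dual coordinates. For each pair $(i,\beta)$ we introduce new coordinates $(c,s)\in\bR^2$.

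For $\beta\ne\beta_*$ we have $\kappa_\beta=0$, and we put $l_{i\beta}=e^c$ and $\tau_{i\beta}=se^{-c}$. Then $\tau_{i\beta}\,dl_{i\beta}=s\,dc$.

For $\beta=\beta_*$, define $\nabla\psi\in\fm$ by $d\psi=\pa_c\psi\,dc+B(\nabla\psi,h\inv dh)$. The invariance of $\psi$ shows that $\nabla\psi$ is equivariant under conjugation, and hence fixed by $\Ad(h)$. Given $\chi'\in\cC$ with holonomies $h_i$, put
\[
l_{i\beta}=\psi(c,h_i),\qquad\tau_{i\beta}=s/\pa_c\psi(c,h_i),\qquad X_i=-\tau_{i\beta}\nabla\psi(c,h_i),
\]
and let $\chi$ be the twist of $\chi'$ by the $X_i$. Twisting changes none of the $h_i$. So from $(l,\tau,\chi)$ we recover first $c$, then $s$, then the $X_i$, and finally $\chi'$. We have therefore defined a bijection, analytic in both directions, from $\bR^{2r(3g-3)}\times I^{2g-2}\times\cC$ onto the domain \eqref{eq:dom}. By construction
\[
\tau_{i\beta}\,dl_{i\beta}+B(X_i,h_i\inv dh_i)=s\,dc .
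\]
By Lemma \ref{lem:twist}, the form \eqref{eq:main} pulls back to $\sum ds\wedge dc+\sum_jx_j^*\omega_I+(\chi')^*\omega_\cC$. The linear factor has dimension $2r(3g-3)+(2g-2)(2N-2r)=(2g-2)\dim\fg_\Theta$. This gives the first symplectomorphism. Applied to the split group $G_\Theta$, it identifies the linear factor with $\mathrm{Hit}(\Sg,G_\Theta)$, which gives the second. It also shows that $\omega$ is exact when $\Theta=\Delta$.

Finally let $\Theta\ne\Delta$. Then $K$ contains a circle $\exp(\bR X)$. This circle centralizes $\fg_\Theta$ and fixes the principal circle of flags pointwise. Take a principal Fuchsian representation, and multiply its values on the two standard generators of one handle by $\exp(\theta_1X)$ and $\exp(\theta_2X)$. This gives a smooth torus of positive representations, all with the same boundary map. On it, $\omega=\pm B(X,X)\,d\theta_1\wedge d\theta_2$, and $B(X,X)<0$. So $\omega$ has a non-zero period and is not exact.
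\end{proof}

\begin{thebibliography}{BCGGO}\small
\bibitem[AMM]{AMM} A. Alekseev, A. Malkin and E. Meinrenken, Lie group valued moment maps, J. Differential Geom. 48 (1998).
\bibitem[AGRW]{AGRW} D. Alessandrini, O. Guichard, E. Rogozinnikov and A. Wienhard, Noncommutative coordinates for symplectic representations, arXiv:1911.08014.
\bibitem[BGLPW]{BGLPW} J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti and A. Wienhard, Positivity, cross-ratios and the collar lemma, preprint (2024).
\bibitem[BD]{BD} F. Bonahon and G. Dreyer, Parameterizing Hitchin components, Duke Math. J. 163 (2014).
\bibitem[BSZ]{BSZ} F. Bonahon, Y. S\"ozen and H. Zeybek, The symplectic structure of the $\mathrm{PGL}_n(\bR)$-Hitchin component, arXiv:2409.04905.
\bibitem[BCGGO]{BCGGO} S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen and A. Oliveira, A general Cayley correspondence and higher rank Teichm\"uller spaces, Ann. of Math. 200 (2024).
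\bibitem[CJK]{CJK} S. Choi, H. Jung and H. C. Kim, Symplectic coordinates on $\mathrm{PSL}_3(\bR)$-Hitchin components, arXiv:1901.04651.
\bibitem[FK]{FK} J. Faraut and A. Kor\'anyi, Analysis on symmetric cones, Oxford University Press, 1994.
\bibitem[FTWZ]{FTWZ} X. Flamm, N. Tholozan, T. Wang and T. Zhang, Positive representations over real closed fields, arXiv:2601.05102.
\bibitem[FG]{FG} V. Fock and A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).
\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, Spectral networks, Ann. Henri Poincar\'e 14 (2013).
\bibitem[G1]{G1} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).
\bibitem[G2]{G2} W. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. 85 (1986).
\bibitem[GS]{GS} A. Goncharov and L. Shen, Quantum geometry of moduli spaces of local systems and representation theory, arXiv:1904.10491.
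\bibitem[GLW]{GLW} O. Guichard, F. Labourie and A. Wienhard, Positivity and representations of surface groups, arXiv:2106.14584.
\bibitem[GRW]{GRW} O. Guichard, E. Rogozinnikov and A. Wienhard, Parametrizing spaces of positive representations, arXiv:2210.11605.
\bibitem[GW]{GW} O. Guichard and A. Wienhard, Generalizing Lusztig's total positivity, Invent. Math. 239 (2025); arXiv:2208.10114.
\bibitem[IM]{IM} M. Ionita and B. Morrissey, Spectral networks and non-abelianization, arXiv:2103.12285.
\bibitem[Ka]{Ka} N. Kawazumi, A topological proof of Wolpert's formula for the Weil-Petersson symplectic form in terms of the Fenchel-Nielsen coordinates, arXiv:2408.04937.
\bibitem[Kim]{Kim} H. C. Kim, The symplectic global coordinates on the moduli space of real projective structures, J. Differential Geom. 53 (1999).
\bibitem[KR]{KR} C. Kineider and E. Rogozinnikov, On partial abelianization of framed local systems, arXiv:2212.08393.
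\bibitem[Se]{Se} P. \v Severa, Moduli spaces of flat connections and Morita equivalence of quantum tori, Doc. Math. 17 (2012).
\bibitem[St]{St} T. Strubel, Fenchel-Nielsen coordinates for maximal representations, arXiv:1204.0719.
\bibitem[SWZ]{SWZ} Z. Sun, A. Wienhard and T. Zhang, Flows on the PGL(V)-Hitchin component, arXiv:1709.03580.
\bibitem[SZ]{SZ} Z. Sun and T. Zhang, The Goldman symplectic form on the PGL(V)-Hitchin component, arXiv:1709.03589.
\bibitem[W]{W} S. Wolpert, On the Weil-Petersson geometry of the moduli space of curves, Amer. J. Math. 107 (1985).
\end{thebibliography}

\end{document}
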